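# On the failure of monotonicity for smooth anisotropic minimal surfaces.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that, unless an even elliptic integrand is a linear image of the area, its smooth immersed stationary hypersurfaces satisfy no monotonicity inequality, whatever multiplicative constant is allowed.

**Key Words:** Anisotropic minimal surfaces, monotonicity formula, area ratios, gluing, optimal partitions

**AMS Subject Classification:** 53A10, 49Q05

# 1 - Introduction.

**1.1 - Introduction and main result.** Much of the local theory of minimal surfaces rests on the monotonicity formula, which bounds area ratios at small scales both from below and from above. In this paper we determine which anisotropic energies retain the upper bound.

An *elliptic integrand* will be a norm $F$ on $\mathbb R^{n+1}$, smooth away from the origin, such that $D^2F(\nu)$ is positive definite on $\nu^\perp$ for all $\nu\neq0$. A hypersurface with unit normal $\nu$ is *$F$-minimal* when it is critical for $\int F(\nu)$. We call $F$ *ellipsoidal* when $F^2$ is a quadratic form. In this case a linear change of variables turns the energy into the area, so that there is a constant $C$ such that

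$$\mathrm{Vol}(\Sigma\cap B_r)\leq Cr^n\,\mathrm{Vol}(\Sigma)\tag{1.1}$$

for all $r<1$ and every $F$-minimal hypersurface $\Sigma$ properly immersed in the unit ball $B_1$.

Allard showed in [1] that a monotonicity identity of the classical form forces $F$ to be ellipsoidal (see also [15]). This does not exclude (1.1), and the missing area ratio bounds are a recognised obstacle in the theory (c.f. [6] & [7]). The lower bound has recently turned out to hold for every $F$. It follows from the Michael-Simon inequalities of De Philippis & Pigati [5], Firester & Tsiamis [9] and De Philippis, Gennaioli, Pigati & Rindler [4]. As is pointed out in [5], these inequalities give no upper bound. Upper bounds are available for minimising boundaries [2] and for min-max hypersurfaces (c.f. [6]), where they come from comparison arguments.

We show that (1.1) fails for every other integrand, and that it already fails for hypersurfaces without singularities.

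**Theorem A**

*Let $n\geq2$ and let $F$ be an elliptic integrand on $\mathbb R^{n+1}$ which is not ellipsoidal. There exists $\delta>0$ with the following property. For all $C>0$, there exist $r\in]0,1[$ and a smooth, connected, two-sided $F$-minimal hypersurface $\Sigma$ of finite volume, properly immersed in $B_1$, such that*

$$\mathrm{Vol}(\Sigma\cap B_r)>Cr^n\big(\mathrm{Vol}(\Sigma)+\mathrm{Vol}(\Sigma)^{1+\delta}\big).$$

*In particular, (1.1) holds for smooth hypersurfaces if and only if $F$ is ellipsoidal.*

**Remark:** The integrand may be real analytic and arbitrarily close to the area.

**Remark:** Along the way we construct, for every non-ellipsoidal $F$ on $\mathbb R^3$, a complete branched $F$-minimal surface of finite total curvature having more sheets through the origin than at infinity (Theorem 3.2.4).

**Remark:** Our examples have self-intersections, and we have no bound on their volumes independent of $C$. We do not decide whether (1.1) holds for embedded hypersurfaces, nor whether the area ratios are bounded by some rapidly growing function of $\mathrm{Vol}(\Sigma)$.

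**1.2 - Techniques.** In $\mathbb R^3$, we repeatedly cut out sheets passing through the origin and glue in a very small copy of a complete surface which returns more sheets than it consumes. The insertion of small surfaces of finite total curvature is familiar from the work of Mazzeo & Pacard [13], and we perform it by opening nodes, as Traizet does in [20].

There is no Weierstrass representation here. However, once the Gauss map is fixed, the support function solves a linear Schrödinger equation. For the area, this is the point of view of Rosenberg & Toubiana [16] and Montiel & Ros [14], and the anisotropic Gauss map is studied by Inoue in [12]. Linearity reduces the gluing to one estimate and a count of dimensions, in the spirit of the limit linear series of Eisenbud & Harris [8].

The gain comes from stability. For the area, the argument of Barbosa & do Carmo [3] shows that an unstable disc has spherical area greater than $2\pi$, so that a branched cover of the sphere of degree $d$ contains at most $2d$ disjoint unstable discs. We show that this bound fails for every non-ellipsoidal integrand. We convert the surplus discs into surplus sheets by an extremal problem which combines that of Strebel [17] with the spectral partitions and double covers of Helffer, Hoffmann-Ostenhof & Terracini [11].

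**1.3 - Overview.** Section 2 develops the linear theory. In Section 3, we construct a complete surface with surplus sheets and make it non-degenerate. In Section 4, we carry out the gluing, and we use it to remove branch points. In Section 5, we iterate the construction and prove Theorem A. Conventions and standard results are collected in Appendix A.

# 2 - The linear theory.

**2.1 - The support function.** Until Section 5.2 we work in $\mathbb R^3$, and the letter $n$ denotes multiplicities. Let $A(\nu)$ be the restriction of $D^2F(\nu)$ to $\nu^\perp$, so that $A=\nabla^2F+F\,\mathrm{Id}$ over $\mathbb S^2$, and let $A^c$ be its cofactor. A surface with shape operator $B$ is $F$-minimal if and only if $\mathrm{Tr}(A(\nu)B)=0$.

Given a function $f$ over an open subset of $\mathbb S^2$, the map $\nabla f+f\nu$ has derivative $\nabla^2f+f\,\mathrm{Id}$. Where it is an immersion, its normal is $\nu$, and it is $F$-minimal if and only if $\mathrm{Tr}(A^c(\nabla^2f+f\,\mathrm{Id}))=0$. Since $A$ is a Codazzi tensor, $A^c$ is divergence free, and this equation reads

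$$\mathrm{div}(A^c\nabla f)+\mathrm{Tr}(A)f=0.\tag{2.1}$$

Let $S$ denote $\mathbb S^2$ with the conformal structure of the metric $A$. In a holomorphic coordinate $\zeta$, the substitution $u=(\det A)^{1/4}f$ turns (2.1) into $u_{\zeta\bar\zeta}+Vu=0$, with $V$ smooth and real. The components of the odd map $\ell:=(\det A)^{1/4}\nu$ solve this equation.

Now let $M$ be a Riemann surface and let $g:M\to S$ be holomorphic and nowhere locally constant. In a holomorphic coordinate $z$, set

$$Lu:=\Delta u+Wu,\qquad Q(u):=\int|\nabla u|^2-Wu^2,\qquad W:=4V(g)|g_z|^2.$$

We view $Lu$ as a density, and we call $u$ a *solution* when $Lu=0$. Away from the critical points of $g$, define $w$ and the $\mathbb R^3$-valued map $X=X_u$ by

$$w:=u_z/g_z,\qquad\langle X,\ell(g)\rangle=u,\qquad\langle X,\ell_\zeta(g)\rangle=w.\tag{2.2}$$

Locally, $X$ is the map $\nabla f+f\nu$ composed with $g$, and $|X|$ is comparable to $|u|+|w|$. Adding $\langle\xi,\ell(g)\rangle$ to $u$ translates $X$ by $\xi$. The equation $Lu=0$ becomes

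$$du=2\mathrm{Re}(w\,dg),\qquad w_{\bar z}=-V(g)\,u\,\overline{g_z}.\tag{2.3}$$

By elliptic regularity for (2.3), $X$ extends smoothly across any puncture near which it is bounded.

Set $q:=\langle X_z,\ell_\zeta(g)\rangle=w_z-g_z\langle X,\ell_{\zeta\zeta}(g)\rangle$. This is a section of $K_M\otimes g^*K_S$.

**Lemma 2.1.1**

*Suppose that $X$ is smooth and nowhere locally constant. The zeroes of $q$ are isolated and have positive winding numbers. Away from them, $X$ is an $F$-minimal immersion with normal $g$.*

**Proof:** By (2.2) and (2.3), $X_z$ is orthogonal to $\ell(g)$ and $\ell_{\bar\zeta}(g)$. Thus $X_z=q\,e(g)$, where $e$ is the vector dual to $\ell_\zeta$ in the basis $(\ell,\ell_\zeta,\ell_{\bar\zeta})$ of $\mathbb C^3$. Since $X_{z\bar z}$ is real, pairing it with $\ell_\zeta(g)$ gives $|q_{\bar z}|\leq C|q|$, and the first assertion follows by A.2(1). The second follows from (2.1) where $g_z\neq0$, and by continuity elsewhere. $\square$

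We call the zeroes of $q$ *branch points*.

**2.2 - Zeroes and ends.** Let $b=b(p)$ be the local degree of $g$ at $p$, and choose centred coordinates in which $g=z^b$.

**Lemma 2.2.1**

*Let $u$ be a smooth solution near $p$ and let $n\geq0$. Then $X_u=O(|z|^n)$ if and only if $\partial_z^ju(p)=0$ for $1\leq j<b+n$ and, when $n\geq1$, also $u(p)=0$. In this case*

$$w=\alpha z^n+O(|z|^{n+1}),$$

*where $\alpha$ is a fixed non-zero multiple of $\partial_z^{b+n}u(p)$.*

**Proof:** Choose a smooth $f$ with $f_{\bar z}=-V(g)u\overline{g_z}$. Then $u_z-g_zf$ is holomorphic, so that $w-f$ is meromorphic with a pole of order at most $b-1$. This pole is absent exactly when $\partial_z^ju(p)=0$ for $1\leq j<b$, which proves the case $n=0$.

When $w$ is smooth, $\partial_z^{b+j}u(p)$ is a non-zero multiple of $\partial_z^jw(p)$. If $u(p)=0$ and $w=O(|z|^j)$, then (2.3) shows that $u$ and $w_{\bar z}$ are $O(|z|^{j+1})$, so that the Taylor term of $w$ of degree $j$ is a multiple of $z^j$. The result follows by induction. $\square$

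When $n\geq1$ and $\alpha\neq0$, we call $p$ a *zero* of *multiplicity* $n$ and *normal* $g(p)$. Near such a point, $X=2\mathrm{Re}(\alpha z^ne(g(p)))+O(|z|^{n+1})$. It therefore contributes $n$ to the density of $X$ at the origin, and $q$ has winding number $n-1$ about it.

If $u$ has a pole of order $m\geq0$ at $p$, in the sense of A.2(3), then

$$w=\beta z^{-n}+o(|z|^{-n}),\qquad u=o(|z|^{-n}),\tag{2.4}$$

with $\beta\neq0$ and $n=m+b$. If $u$ is smooth and $X$ is unbounded, the preceding proof gives (2.4) with $1\leq n<b$. In either case we call $p$ an *end* of *multiplicity* $n$ and *normal* $g(p)$. These expansions may be differentiated, so that $q$ has winding number $-n-1$ about $p$.

Suppose that $M$ is a sphere and that $X$ is non-constant, with ends of multiplicities $n_j$. Since $K_M\otimes g^*K_S$ has degree $-2-2\deg(g)$,

$$\#\{\text{zeroes of }q\}=\sum_j(n_j+1)-2-2\deg(g).\tag{2.5}$$

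In particular, the only smooth solutions over $S$ are the functions $\langle\xi,\ell\rangle$.

**2.3 - Bordered and complete surfaces.** We will use two kinds of triples $\Sigma=(M,g,h)$, where $h$ is a solution and $X=X_h$ is nowhere locally constant.

We call $\Sigma$ a *bordered surface* when $M$ is compact, each component of $M$ has non-empty smooth boundary, $g$ extends holomorphically past $\partial M$ with no critical point on $\partial M$, and $X$ is smooth over $M$.

We call $\Sigma$ a *complete surface* when $M$ is closed and connected, $h$ has a finite, non-empty set of poles, and $X$ is smooth elsewhere. Its ends then satisfy $n\geq b$.

We denote by $Z(\Sigma)$ and $N(\Sigma)$ the sums of the multiplicities of the zeroes and of the ends respectively. Bordered surfaces have the following Runge property.

**Lemma 2.3.1**

*Over a bordered surface, any finite collection of the values $u(p)\in\mathbb R$ and $\partial_z^ju(p)\in\mathbb C$, $j\geq1$, at interior points can be prescribed by a smooth solution $u$.*

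**Proof:** Let $T$ be a real combination of these functionals which annihilates all solutions. It annihilates the Dirichlet kernel, so that $Lv=T$ for some distribution $v$ vanishing along $\partial M$. By Green's formula, the normal derivative of $v$ annihilates the boundary values of all solutions. By the Fredholm alternative, it is the normal derivative of an element of the Dirichlet kernel, which we subtract from $v$.

By unique continuation, $v$ is now supported at finitely many points. If $v\neq0$, the top order part of $Lv$ at one of them is divisible by $\partial_z\partial_{\bar z}$. Since $T$ contains no mixed derivatives, $v=0$ and $T=0$. $\square$

A *marking* of a complete surface is a set of zeroes, each declared *pinned* or *free*, where free zeroes are required to be simple. Let $E(\Sigma)$ be the space of solutions $u$ such that $X_u$ is $O(|z|^{-n})$ at each end of multiplicity $n$, is $O(|z|^n)$ at each pinned zero of multiplicity $n$, and is smooth elsewhere. Since $L$ has index zero, Lemma 2.2.1 and A.2(3) give

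$$\dim E(\Sigma)\geq\iota(\Sigma):=\sum_{\rm ends}\big(2(n-b)+1\big)-\sum_{\text{other points}}2(b-1)-\sum_{\rm pinned}(2n+1).\tag{2.6}$$

We call $\Sigma$ *regular* when equality holds and the evaluations $u\mapsto u(p)$ at the free zeroes are linearly independent over $E(\Sigma)$.

Let $p$ be a free zero. If $X_u$ is $C^2$-close to $X$ near $p$, then $w$ has a unique zero $\tilde p$ near $p$. We call $u(\tilde p)$ the *height* of $u$ at $p$. When it vanishes, $\tilde p$ is a simple zero of $X_u$. Since $du(\tilde p)=0$, the derivative of the height at $h$ is evaluation at $p$.

**2.4 - Tilting, and surfaces of Enneper type.** Given $p_1,\dots,p_J\in M$ and a small $\tau\in\mathbb C^J$, define $g_\tau$ by composing $g$, near each $p_j$, with the diffeomorphism $\zeta\mapsto\zeta+\tau_j\chi(\zeta)$. Here $\chi$ is a cut-off function with small support, equal to $1$ near $g(p_j)$. We furnish $M$ with the conformal structure for which $g_\tau$ is holomorphic. This structure is unchanged near the $p_j$, the critical points and the marked points. We call this operation *tilting*.

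**Lemma 2.4.1**

*Let $\Sigma$ be regular. Every sufficiently small perturbation of the normals of its ends is realised by a regular surface whose ends and marked zeroes have the same multiplicities.*

**Proof:** Tilt at the ends, and let $E_\tau$ be the corresponding spaces of solutions. Identify $u$ with the restriction of $X_u$ to the complement of small discs about the ends. By elliptic estimates, A.2(3) and (2.6), Lemma A.3.1 applies. Thus $E_\tau$ has dimension $\iota(\Sigma)$ and varies continuously. The heights at the free zeroes define a submersion over $E_0$ at $h$, so that they all vanish at some $h_\tau\in E_\tau$ close to $h$. The remaining requirements are open conditions. $\square$

The next lemma will allow us to change the normal of any number of sheets at the cost of only two.

**Lemma 2.4.2**

*Let $\nu\in S$, let $U\subseteq S$ be open and non-empty, and let $n\geq3$. There exists a regular surface having a single end, of multiplicity $n$ and normal $\nu$, and $n-2$ free zeroes with normals in $U$.*

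**Proof:** Take $M=S$, $g=\mathrm{Id}$ and $m=n-1$. Let $\zeta$ be centred at a point $p\in U\setminus\{\nu\}$. The space $E$ of solutions having a pole of order at most $m$ at $\nu$ has dimension at least $2m+1$. By (2.5), $q$ has at most $m-2$ zeroes unless $X_u$ is constant. It follows by Lemma 2.2.1 that the map

$$E\to\mathbb R\times\mathbb C^m;\quad u\mapsto(\partial_\zeta^ju(p))_{0\leq j\leq m}$$

is injective, and hence bijective.

For a complex polynomial $P$ of degree at most $m$, let $u_{\epsilon,P}\in E$ have the same image under this map as $\mathrm{Re}\,P(\zeta/\epsilon)$. The lowest Taylor term of a solution is harmonic, so that $u_{\epsilon,P}(\epsilon\zeta)\to\mathrm{Re}\,P(\zeta)$ locally smoothly as $\epsilon\to0$.

Let $P_0$ be $i$ times the Chebyshev polynomial of degree $m$. The function $\mathrm{Re}\,P_0$ has $m-1$ non-degenerate critical points, and vanishes at all of them. By Lagrange interpolation, these critical values depend submersively on $P$. There are therefore $P_\epsilon\to P_0$ such that $u_{\epsilon,P_\epsilon}$ defines $m-1$ simple zeroes near $p$, with independent evaluations.

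Finally, $\epsilon^mu_{\epsilon,P_\epsilon}$ converges to a solution vanishing to order exactly $m$ at $p$. By (2.5), this limit has a pole of order exactly $m$, and so too does $u_{\epsilon,P_\epsilon}$ for small $\epsilon$. $\square$

# 3 - A surface with surplus sheets.

We suppose henceforth that $F$ is not ellipsoidal.

**3.1 - Packing unstable discs.** Let $\mathcal F$ be the manifold of orthonormal pairs $(a,\nu)$, and set $\omega(a,\nu):=A^c(\nu)(a,a)>0$.

**Lemma 3.1.1**

*There exists $\varphi\in C^\infty(\mathcal F)$ such that*

$$\int_{\nu\perp a}\omega\varphi\,d\nu>0\ \text{ for all }a,\qquad\int_{a\perp\nu}\varphi\,da<0\ \text{ for all }\nu.$$

**Proof:** Suppose the contrary. By the Hahn-Banach theorem in $C(\mathbb S^2)\times C(\mathbb S^2)$, there are non-negative measures $\alpha$ and $\beta$ over $\mathbb S^2$, not both zero, such that

$$\mu:=da\,d\beta(\nu)=\omega\,d\nu\,d\alpha(a)$$

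as measures over $\mathcal F\cong\mathrm{SO}(3)$. Let $Y_1$ and $Y_2$ be the invariant fields which rotate $a$ about $\nu$ and $\nu$ about $a$. Viewing $\mu$ as a distribution by means of the Haar measure, we have $Y_1\mu=0$ and $Y_2\mu=(Y_2\log\omega)\mu$. Thus $[Y_1,Y_2]\mu$ is also a smooth multiple of $\mu$. These three fields span, so that $\mu$ is smooth and nowhere zero.

It follows that $\alpha$ and $\beta$ have positive densities and that $\omega(a,\nu)=\beta(\nu)/\alpha(a)$. The homogeneous extension $P$ of $1/\alpha$ of degree $2$ is therefore quadratic over every plane. It satisfies the parallelogram law, and so is a positive definite quadratic form, with $A^c(\nu)=\beta(\nu)P|_{\nu^\perp}$.

Let $F_0^2$ be the positive quadratic form whose cofactor is $P$. A direct calculation gives $A_0^c(\nu)=F_0(\nu)^{-3}P|_{\nu^\perp}$. Hence $d(DF)=f\,d(DF_0)$ over $\mathbb S^2$ for some function $f$, and $df\wedge d(DF_0)=0$. Since $DF_0$ is an immersion, $f$ is constant. Then $F-fF_0$ is both linear and even, so that $F$ is ellipsoidal, which is absurd. $\square$

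**Lemma 3.1.2**

*There exist a closed, connected Riemann surface $M$, a holomorphic map $g:M\to S$ of degree $d\geq1$, and smooth discs $D_1^0,\dots,D_k^0\subset M$, with $k>2d$, such that $\lambda_1(D_i^0)<0<\lambda_2(D_i^0)$. The closures of these discs are disjoint and contain no critical point of $g$.*

**Proof:** Extend $\varphi$ smoothly to $\mathbb S^2\times\mathbb S^2$ and set $D_a:=\{\nu:\langle a,\nu\rangle+t\varphi(a,\nu)>0\}$. For $t=0$ this is a hemisphere. The first eigenvalue of (2.1) there is zero, with eigenfunction $\langle a,\nu\rangle$. By Hadamard's formula, its derivative in $t$ is a negative multiple of $\int_{\nu\perp a}\omega\varphi\,d\nu$. On the other hand, for fixed $\nu$, the set $\{a:\nu\in\overline D_a\}$ has area

$$2\pi+t\int_{a\perp\nu}\varphi\,da+O(t^2).$$

Fix a small $t>0$. Then $\lambda_1(D_a)<0<\lambda_2(D_a)$ for all $a$. Furthermore, the indicator function of $\{(a,\nu):\nu\in\overline D_a\}$ lies below a continuous function whose mean in $a$ is less than $1/2$ for all $\nu$. Approximating this mean, uniformly in $\nu$, by averages over equidistributed points $a_1,\dots,a_k$, we find an integer $d<k/2$ such that no point lies in more than $d$ of the discs $\overline D_{a_i}$.

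Triangulate $S$ so finely that each closed triangle meets at most $d$ of these closed discs. Take $d$ copies of each triangle, and label distinct copies by the discs that it meets. Along each edge, join the copies by a bijection which matches the labels common to both sides. The result is a branched cover of degree $d$. The copies labelled $i$ define an unramified lift of $\overline D_{a_i}$, and these lifts are disjoint. The inequality $k>2d$ holds for at least one component. $\square$

**3.2 - The extremal partition.** Fix a smooth conformal metric over $M$, and let $O$ be the complement of the closures of the $D_i^0$. Choose an $\eta$-dense subset $\{p_1,\dots,p_J\}$ of $O$, with $J\geq4$, containing all critical points of $g$.

A *configuration* is a family of disjoint discs $D_1,\dots,D_k,\Omega_1,\dots,\Omega_J$ such that $\lambda_1(D_i)\leq0$ and $p_j\in\Omega_j$. Configurations exist by Lemma 3.1.2.

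**Lemma 3.2.1**

*If $\eta$ is sufficiently small, there exists $c>0$ such that $\lambda_1(\Omega_j)\geq c$ for every configuration and every $j$.*

**Proof:** Otherwise, along a sequence $\eta\to0$, there are configurations in which some $\Omega_j$ has $\lambda_1\leq\eta$. The normalised first eigenfunctions of $D_1,\dots,D_k,\Omega_j$ are bounded in $H^1(M)$. Let $u$ be one of them. It vanishes over a continuum containing all but at most one of the points $p_l$.

Let $x$ lie in a fixed compact subset of $O$. For small $\eta$, the ball $B_{3\eta}(x)$ contains two of the $p_l$, so that this continuum meets every circle about $x$ of radius between $3\eta$ and $6\eta$. The Poincaré inequality then gives

$$\int_{B_{6\eta}(x)}u^2\leq C\eta^2\int_{B_{6\eta}(x)}|\nabla u|^2.$$

Summing over a cover of bounded overlap, we see that every weak limit of the eigenfunctions vanishes over $O$. We obtain $k+1$ non-zero functions in $H_0^1(\bigcup D_i^0)$, with vanishing pairwise products and with $Q\leq0$. Thus $Q\leq0$ over their span, which contradicts $\lambda_2(D_i^0)>0$. $\square$

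Fix such an $\eta$. Each $\Omega_j$ has a positive Green's function $G_j$, with $-LG_j=2\pi\delta_{p_j}$. In a fixed coordinate centred at $p_j$, write

$$G_j=-\log|z|+\mathcal R(\Omega_j)+o(1).$$

We will use a variational formula for $\mathcal R$. Let $G_*$ be a cut-off fundamental solution supported in a small disc $U\subseteq\Omega_j$, so that $LG_*=-2\pi\delta_{p_j}+f$ with $f$ smooth. Then $\psi:=G_j-G_*$ solves $-L\psi=f$, and $2\pi\psi(p_j)=\int f\psi+\int fG_*$. Hence, among domains containing $U$,

$$2\pi\mathcal R(\Omega_j)=\text{const}+\sup_{\psi\in H_0^1(\Omega_j)}\Big(2\int f\psi-Q(\psi)\Big).\tag{3.1}$$

**Lemma 3.2.2**

*Some configuration maximises $\sum_j\mathcal R(\Omega_j)$.*

**Proof:** Since $\lambda_1(D_1)\leq0$, the area of $D_1$ is bounded below, and so too is the first eigenvalue of the Laplacian over $\Omega_j$. By A.2(4) and duality, the Green's function $G_j^0$ of the Laplacian is bounded in $L^2$. Since $-L(G_j-G_j^0)=WG_j^0$, Lemma 3.2.1 and A.2(4) show that $G_j-G_j^0$ is uniformly bounded. Thus $\mathcal R(\Omega_j)$ differs by a bounded amount from the logarithm of the conformal radius of $\Omega_j$ at $p_j$.

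The Riemann maps of $(\Omega_j,p_j)$ omit three fixed points of $M$, and therefore form a normal family. It follows that each $\mathcal R(\Omega_j)$ is bounded above. Along a maximising sequence each is then also bounded below, and we may suppose that the Riemann maps have non-constant limits. In particular, $\Omega_j$ contains a fixed disc about $p_j$.

We may also suppose that the complements of all the discs converge in the Hausdorff sense. The complements of the limits are disjoint open sets, and each of their compact subsets eventually lies in the corresponding disc. A Jordan curve in one of these sets thus eventually bounds a Jordan domain inside that disc. It bounds at most two Jordan domains in $M$, so that one of them lies in the limiting set. The components of these sets are therefore discs.

By A.2(5) and the lower semicontinuity of $Q$, the limit of $D_i$ has a component with $\lambda_1\leq0$, which we keep. From the limit of $\Omega_j$ we keep the component containing $p_j$, observing that $Q\geq0$ over the others. By A.2(5) and (3.1), the resulting configuration is maximal. $\square$

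The regularity of partitions which are stationary under inner variations is studied in general by Tavares & Terracini in [19]. In the present case there is a short direct argument.

**Lemma 3.2.3**

*For a maximal configuration, there is a continuous function $u\geq0$ over $M\setminus\{p_j\}$ which is a positive solution over each $D_i$, is a positive multiple of $G_j$ over each $\Omega_j$, and vanishes over the complement $\mathcal N$ of these discs. It is Lipschitz near $\mathcal N$. Near all but finitely many points of $\mathcal N$, it is the absolute value of a smooth solution with non-vanishing gradient.*

**Proof:** Let $Y$ be a vector field vanishing near the $p_j$, let $\Phi_s$ be its flow, and set $I_v(Y):=\partial_sQ(v\circ\Phi_s^{-1})|_{s=0}$, where $Q$ is computed near the support of $Y$. For each $i$ with $\lambda_1(D_i)=0$, let $\phi_i>0$ be the first eigenfunction.

No $Y$ makes $\sum_jI_{G_j}(Y)$ and all the $I_{\phi_i}(Y)$ negative. Indeed, for small $s>0$, $\Phi_s$ would then yield a configuration which, by (3.1), is better. By separation in finite dimensions, there are $\mu_0,\mu_i\geq0$, not all zero, such that

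$$u:=\sqrt{\mu_0}\sum_jG_j+\sum_i\sqrt{\mu_i}\,\phi_i$$

satisfies $I_u=0$. This function is continuous away from the $p_j$, since the complement of each disc is a non-trivial continuum.

Consider a small coordinate disc, free of the $p_j$ and centred on a zero of $u$. It carries a positive solution $\sigma$. Set $\tilde u:=u/\sigma$. To first order, an inner variation of $\tilde u$ differs from one of $u$ by a variation $\chi u$, with $\chi$ smooth and compactly supported. The first variation of $Q$ in the direction $\chi u$ vanishes, by the equation in each disc. Thus $\tilde u$ is stationary for $\int\sigma^2|\nabla\tilde u|^2$ under inner variations. In terms of $H:=\sigma^2\tilde u_z^2$, this means that

$$H_{\bar z}=-(\sigma^2)_z|\tilde u_z|^2.$$

Hence $|H_{\bar z}|\leq C|H|$. By A.2(1), $H$ lies in every $W^{1,p}_{\rm loc}$, and it either vanishes identically or has isolated zeroes. In particular, $u$ is Lipschitz, and its zero set either fills the coordinate disc or has measure zero there. The interior of $\{u=0\}$ is thus open and closed in $M\setminus\{p_j\}$, and so is empty. It follows that every disc of the configuration occurs in $u$ with a positive coefficient.

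Near a point where $H\neq0$, set $\psi:=\sqrt H/\sigma$. Where $u>0$, we have $\psi=\pm\tilde u_z$ with locally constant sign. Since this holds almost everywhere and $\psi\in W^{1,p}$, we have $\psi=v_z$ for a real $v$ satisfying $\mathrm{div}(\sigma^2\nabla v)=0$. Thus $v$ is smooth, $\nabla v\neq0$, and $\nabla\tilde u=\pm\nabla v$ almost everywhere.

Locally, then, $\tilde u=\theta(v)$, where $\theta\geq0$ is affine of slope $\pm1$ over each interval where it is positive. No such interval has two zeroes as its end points, so that $\theta$ has at most one zero. Near a point of $\mathcal N$, we obtain $u=|\sigma(v-v_0)|$ for some constant $v_0$, as desired. $\square$

**Theorem 3.2.4**

*There exists a complete surface $\Sigma$ with $Z(\Sigma)>N(\Sigma)$. Furthermore, the poles of its function $h$ are logarithmic, every critical point of its Gauss map is an end or a zero, and some nodal domain of $h$ has $\lambda_1>0$.*

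**Proof:** Away from the exceptional points of Lemma 3.2.3, there are two germs of solutions $h$ with $|h|=u$ at each point. They define a double cover, which is trivial near the $p_j$ and extends to a branched cover $\hat M\to M$. Let $\hat g:\hat M\to S$ be the induced map, of degree $2d$. The function $h$ is a solution over $\hat M$ with $2J$ logarithmic poles. It is bounded, and hence smooth, at the exceptional points.

At a ramification point of $\hat M\to M$, the local degree of $\hat g$ is $2$, and $h$ is odd. Since $u$ is Lipschitz, $h$ vanishes there to order at least $2$, and so at least $3$. All other critical points of $\hat g$ are poles. By Lemma 2.2.1, $X_h$ is smooth away from the poles, and a point where $h$ vanishes to order $s\geq2$ is a zero of multiplicity $s-b$. Each pole is an end of multiplicity $b$.

By A.2(2), the nodal set of $h$ is a finite graph whose vertices have valence $2s$. Its complement consists of $2(k+J)$ discs. The formulae of Euler and Riemann-Hurwitz give

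$$2(k+J)-\sum_{\rm zeroes}(s-1)=\chi(\hat M)=4d-\sum_{\rm zeroes}(b-1)-\sum_{\rm ends}(b-1),$$

that is,

$$\sum_{\rm zeroes}(s-b)-\sum_{\rm ends}b=2(k-2d)>0.$$

If $\hat M$ consists of two copies of $M$, we keep one of them. The last assertion follows from Lemma 3.2.1. $\square$

**3.3 - Auxiliary ends.** The surface just constructed need not be regular. We remedy this by adding small ends of multiplicity $2$, each accompanied by two simple zeroes.

**Theorem 3.3.1**

*There exists a regular surface $\Sigma_*$ whose marked zeroes have total multiplicity $Z_*>N(\Sigma_*)$.*

**Proof:** Let $\Sigma=(M,g,h)$ be as in Theorem 3.2.4, with all zeroes pinned. Let $\mathcal V$ be the finite-dimensional space of solutions $v$ which have a pole of order less than $s$ at each point where $h$ vanishes to order $s\geq2$, are smooth elsewhere, and vanish at the ends. This is the cokernel of the problem defining $E(\Sigma)$. Thus $\dim E(\Sigma)=\iota(\Sigma)+\dim\mathcal V$. Likewise, for a source $T$ supported away from the ends and zeroes, the equation $Lu=T$ can be solved under the conditions defining $E(\Sigma)$ if and only if $T|_{\mathcal V}=0$. We may suppose that $\mathcal V\neq0$.

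We first show that any $v\in\mathcal V$ which vanishes along the nodal set of $h$ is zero. At a vertex, the leading term of $v$ would vanish along $2s$ equally spaced rays, which is impossible for a pole of order less than $s$. Thus $v$ is smooth. It then vanishes over a nodal domain with $\lambda_1>0$, and so everywhere.

There are therefore regular nodal points whose evaluations form a basis of $\mathcal V^*$. Adjoining a second, nearby basis, we obtain distinct regular nodal points $r_1,\dots,r_l$, whose evaluations span $\mathcal V^*$, and non-zero numbers $\kappa_i^0$ such that

$$\sum_i\kappa_i^0v(r_i)=0\quad\text{for all }v\in\mathcal V.$$

Fix a continuous linear operator $\mathcal G$ which solves the above problem for sources supported near the $r_i$, modulo a complementary space of smooth sources supported elsewhere. Thus $L\mathcal GT=T$ whenever $T|_{\mathcal V}=0$.

Near $r_i$, the map $g$ is unramified, and we choose $z$ such that $h=\mathrm{Re}\,z+O(|z|^2)$. For $z_i$ near $0$, $c\in\mathbb R$ and $\gamma\in\mathbb C$, let $T_i(c,\gamma)$ be the source of

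$$c\,\Gamma(z,z_i)-2\mathrm{Re}\big(\gamma\,\partial_{z'}\Gamma(z,z_i)\big),$$

where $\Gamma$ is as in A.2(3). The two terms behave like $c\log|z-z_i|$ and $\mathrm{Re}(\gamma/(z-z_i))$. Our local model is

$$H_\gamma(\xi):=\mathrm{Re}(\xi+\gamma/\xi)-2\log|\xi|.$$

For $\gamma=-2$, it has non-degenerate critical points $\xi_\pm=1\pm i$, with equal critical values. The derivative in $\gamma$ of the pair of critical values is $\dot\gamma\mapsto\mathrm{Re}(\dot\gamma/\xi_\pm)$, which is an isomorphism from $\mathbb C$ onto $\mathbb R^2$.

Let $\kappa$ be close to $\kappa^0$, let each $\gamma_i$ be close to $-2$, and set $\epsilon_i:=\epsilon\kappa_i$. Let $z_i$ be the real point near $0$ where $h(z_i)=\epsilon_i(2\log|\epsilon_i|+\theta_i)$, for constants $\theta_i$ to be chosen. Define

$$T:=\sum_iT_i(-2\epsilon_i,\epsilon_i^2\gamma_i),\qquad u:=h+\mathcal GT.$$

As $\epsilon\to0$, uniformly in $(\kappa,\gamma)$,

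$$\frac{T(v)}{\epsilon}\to-4\pi\sum_i\kappa_iv(r_i),\qquad\frac{u(z_i+\epsilon_i\xi)}{\epsilon_i}\to\theta_i+\frac{\Lambda_i(\kappa)}{\kappa_i}+H_{\gamma_i}(\xi).$$

The second limit holds in $C^2_{\rm loc}(\mathbb C\setminus\{0\})$, and the linear form $\Lambda_i$ is the limit at $r_i$ of the smooth part of $\mathcal GT/\epsilon$. Choose $\theta_i$ so that the critical values of this limit vanish at $(\kappa,\gamma)=(\kappa^0,-2)$.

Consider the equations which state that $T|_{\mathcal V}=0$ and that $u$ vanishes at its $2l$ critical points near $z_i+\epsilon_i\xi_\pm$. After rescaling, they converge uniformly to a system which is submersive at its solution $(\kappa^0,-2)$. By Brouwer's theorem, they have nearby solutions for small $\epsilon$. We obtain a complete surface $\Sigma_*=(M,g,u)$ having the old ends and pinned zeroes, $l$ new ends of multiplicity $2$, and $2l$ new simple zeroes, which we declare free.

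It remains to verify regularity. The elements of $E(\Sigma_*)$ are those of $E(\Sigma)$ plus the functions $\mathcal G\dot T$, where $\dot T=\sum_iT_i(\dot c_i,\epsilon_i\dot\gamma_i)$ annihilates $\mathcal V$. The map sending $(\dot c,\dot\gamma)$ to $\dot T|_{\mathcal V}$ and to the values of $\mathcal G\dot T$ at the free zeroes has the block form

$$\begin{pmatrix}B_1+o(1)&O(\epsilon)\\O(|\log\epsilon|)&B_2+o(1)\end{pmatrix},$$

with $B_1$ surjective and $B_2$ invertible. Since $\epsilon\log\epsilon\to0$, it is surjective for small $\epsilon$. Hence $\dim E(\Sigma_*)=\iota(\Sigma)+3l=\iota(\Sigma_*)$, and the evaluations are independent. $\square$

# 4 - Surgery.

**4.1 - The joined surface.** Let $\Sigma=(M,g,h)$ be bordered and let $\Sigma'=(M',g',h')$ be complete and marked, with ends $p_1',\dots,p_J'$. Let $p_1,\dots,p_J$ be distinct interior zeroes of $\Sigma$. We say that they *match* the ends when $p_j$ and $p_j'$ have the same multiplicity $n_j$ and the same normal, and we suppose this to be so.

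Let $\Psi$ be a finite-dimensional space of smooth sources over $M'$, supported away from the ends, marked zeroes and critical points. It will be zero except in Section 4.4. Define $E'$ like $E(\Sigma')$, but with $Lu\in\Psi$ in place of $Lu=0$. We assume that

$$\dim E'=\iota(\Sigma')+\dim\Psi.\tag{4.1}$$

Choose coordinates $x$ at $p_j$ and $y$ at $p_j'$ in which $g=x^a$ and $g'=y^b$, omitting the index $j$ where possible. The functions $w$ of the two surfaces have leading terms $\alpha x^n$ and $\beta y^{-n}$. For small $\rho>0$, choose $t$ continuously so that

$$\alpha t^n=\rho\beta.\tag{4.2}$$

Fix a small $R>0$. Over the *neck* $\{xy=t,\ |x|,|y|<2R\}$, consider the map $x^a+y^b$. Where $|x|$ is bounded below, it is the $a$-th power of the coordinate $x(1+y^b/x^a)^{1/a}$, which tends to $x$ as $\rho\to0$. We use this coordinate to attach the neck to $K:=M\setminus\bigcup\{|x|<R/2\}$, and we attach it in the same way to $K':=M'\setminus\bigcup\{|y|<R/2\}$.

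This yields a bordered Riemann surface $M_\rho$ with a holomorphic map to $S$ which has $a+b$ simple critical points in each neck. For small $\rho$, the same coordinates embed any compact subset of $M\setminus\{p_j\}$ or $M'\setminus\{p_j'\}$ in $M_\rho$, compatibly with the maps to $S$. We also allow both surfaces to be tilted by the same $\tau_j$ at $p_j$ and $p_j'$, in which case the map over the neck is $\tau_j+x^a+y^b$.

Fix a finite set $P$ of interior points of $M\setminus\{p_j\}$. The *jet* of $u$ at $p\in P$ will mean $u(p)$ together with $\partial_z^iu(p)$ for $b(p)\leq i\leq i_0$, where $i_0$ is fixed and large. By Lemma 2.3.1, there is a finite-dimensional space $\mathcal B\subseteq C^\infty(\partial M)$, containing $h|_{\partial M}$, with the following two properties. The solutions with boundary values in $\mathcal B$ form a space of dimension $\dim\mathcal B$. Over this space, the conditions of Lemma 2.2.1 at the critical points and at the $p_j$, the leading coefficients at the $p_j$, and the jets at $P$ are all independent. The first property holds as soon as $\mathcal B$ maps onto the cokernel of the Dirichlet problem.

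For $\rho>0$, let $E_{\rho,\tau}$ be the space of functions $u$ over $M_\rho$ such that $Lu\in\Psi$, $u|_{\partial M}\in\mathcal B$, $X_u$ is smooth, and $X_u$ vanishes to the required order at the pinned zeroes of $\Sigma'$.

Let $E_{0,\tau}$ be the space of pairs $(u,u')$ over the tilted surfaces which satisfy the same conditions away from the $p_j$ and $p_j'$, and for which, at these points,

$$X_u=O(|x|^n),\qquad X_{u'}=O(|y|^{-n}),\qquad\alpha(u)/\alpha=\beta(u')/\beta.\tag{4.3}$$

Here $\alpha(u)$ and $\beta(u')$ are the coefficients of $x^n$ and $y^{-n}$ in the corresponding functions $w$. Observe that $(h,h')\in E_{0,0}$.

**Lemma 4.1.1**

*For all small $\rho\geq0$ and $\tau$, $\dim E_{\rho,\tau}\geq\dim E_{0,0}$.*

**Proof:** Since $L$ has index zero, each dimension is at least the number of parameters minus the number of conditions. By (4.1) and the choice of $\mathcal B$, equality holds for $E_{0,0}$. The counts for $\rho=0$ and $\rho>0$ can only differ at the necks. For $\rho>0$, each neck imposes $2(a+b)$ conditions. For $\rho=0$, the zero, the end and the last equation of (4.3) together contribute

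$$-\big(2(a-1)+2n+1\big)+\big(2(n-b)+1\big)-2=-2(a+b).$$

The two counts therefore agree. $\square$

**4.2 - The neck estimate.** We view all these spaces as subspaces of $C^0(K\sqcup K',\mathbb R^3)$, identifying $u$ with $(X_u|_K,\rho^{-1}X_u|_{K'})$ and $(u,u')$ with $(X_u|_K,X_{u'}|_{K'})$.

**Lemma 4.2.1**

*If $R$ is sufficiently small then, for small $(\rho,\tau)$, there are isomorphisms $\mathcal T_{\rho,\tau}:E_{0,0}\to E_{\rho,\tau}$ which depend continuously on $(\rho,\tau)$, with $\mathcal T_{0,0}=\mathrm{Id}$.*

**Proof:** Let $\rho>0$ and let $u\in E_{\rho,\tau}$ have norm at most $1$. Over the annulus $\mathcal A:=\{|x|,|y|\leq R\}$, set $f:=w/x^n$, and let $\|f\|$ be its supremum. Below, $C$ is independent of $R$, whilst $C_R$ may depend on it.

By (4.2), $|f|\leq C_R$ along $\partial\mathcal A$, and $|u|\leq C_R|x|^n$ along $\{|y|=R\}$. Furthermore, $|xg_x|\leq C(|x|+|y|)$. Integrating the first equation of (2.3) radially from $\{|y|=R\}$, and then using the second, we obtain

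$$|u|\leq(C_R+CR\|f\|)|x|^n,\qquad|f_{\bar x}|\leq(C_R+CR\|f\|)\Big(1+\frac{|t|}{|x|^2}\Big).\tag{4.4}$$

Splitting the domain at $|\xi|=|x|/2$ and $|\xi|=2|x|$ gives

$$\int_{\mathcal A}\Big(1+\frac{|t|}{|\xi|^2}\Big)\frac{d\mathrm{Area}(\xi)}{|\xi-x|}\leq CR+C|y|\Big(1+\log\frac R{|y|}\Big)\leq CR.$$

Since $f$ differs from the Cauchy transform of $f_{\bar x}$ by a holomorphic function, the maximum principle yields $\|f\|\leq C_R+CR^2\|f\|$. For small $R$, it follows that

$$|X_u|\leq C_R|x|^n,\qquad\rho^{-1}|X_u|\leq C_R|y|^{-n}.\tag{4.5}$$

Consider now a bounded sequence with $\rho\to0$ and $\tau$ convergent. By (4.5) and elliptic estimates, after extraction, $u$ converges smoothly over compact subsets of $M\setminus\{p_j\}$, and $\rho^{-1}u$ converges smoothly over compact subsets of $M'\setminus\{p_j'\}$. The same holds for the corresponding maps $X$. Convergence holds up to the boundary because $\mathcal B$ is finite-dimensional. The limit satisfies the two bounds in (4.3).

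By Stokes' theorem and (4.4), the means of $f$ over $\{|x|=s\}$ and $\{|y|=s\}$ differ by at most

$$C\int_{\{|x|,|y|\leq s\}}\frac{|f_{\bar x}|}{|x|}\leq C_Rs.$$

Since $f=(\alpha/\beta)\rho^{-1}wy^n$, letting first $\rho$ and then $s$ tend to zero yields the last equation of (4.3). The limit therefore lies in $E_{0,\tau}$.

For sequences in which $\rho$ is identically zero or has a positive limit, the corresponding compactness follows from elliptic estimates, together with A.2(3) or (4.5) respectively. The result now follows by Lemmas 4.1.1 and A.3.1. $\square$

**Lemma 4.2.2**

*Let $(\rho,\tau)\to(0,0)$ with $\rho>0$, and let $u\in E_{\rho,\tau}$ be solutions converging to $(h,h')$. Then $X_u\to X_h$ and $\rho^{-1}X_u\to X_{h'}$ locally smoothly away from the $p_j$ and $p_j'$, and the area of $X_u$ converges to that of $X_h$. Furthermore, for every sufficiently small $s>0$, $X_u$ eventually has no branch point in $\{|x|,|y|\leq s\}$.*

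**Proof:** Smooth convergence was shown above. By (4.5) and interior estimates for (2.3) in the coordinate $\log x$, we have $|\partial_xX_u|\leq C_R|x|^{n-1}$. The region $\{|x|,|y|\leq s\}$ thus has area $O(s^{2n})$, whilst the rest of $M'$ has area $O(\rho^2)$ for fixed $s$. This proves convergence of the area.

In the coordinate $x$, $q$ has winding number $n-1$ along $\{|x|=s\}$. Along $\{|y|=s\}$, it behaves like a multiple of $y^{-n-1}dy/dx$, which is a multiple of $x^{n-1}$. The two winding numbers agree, so that, by Lemma 2.1.1, there is no zero between these circles. $\square$

**4.3 - Inserting a regular surface.** Let $\mathcal S$ be the class of bordered surfaces such that $|X|>1$ along the boundary.

**Theorem 4.3.1**

*Let $\Sigma\in\mathcal S$, let $\Sigma'$ be regular, and suppose that zeroes $p_1,\dots,p_J$ of $\Sigma$ match the ends of $\Sigma'$. There exists a surface in $\mathcal S$, of area arbitrarily close to that of $\Sigma$, which has*

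*(1) all the other zeroes of $\Sigma$, with the same multiplicities and normals; and*

*(2) one zero for each marked zero of $\Sigma'$, with the same multiplicity and arbitrarily close normal.*

**Proof:** Take $\Psi=0$ and $\tau=0$, and let $P$ be the set of the other zeroes. The projection $E_{0,0}\to E(\Sigma')$ is surjective, and the jets at $P$ are independent over its kernel. By regularity, the jets at $P$ and the heights at the free zeroes thus define a submersion over $E_{0,0}$ at $(h,h')$.

The corresponding maps over $E_{\rho,0}$, with heights divided by $\rho$, converge to it in the $C^1$ sense after composition with $\mathcal T_{\rho,0}$. There are therefore $u_\rho\in E_{\rho,0}$, converging to $(h,h')$, which have vanishing heights and the same jets as $h$. We conclude by Lemmas 2.2.1 and 4.2.2. $\square$

**4.4 - Removing branch points.**

**Theorem 4.4.1**

*Let $\Sigma\in\mathcal S$, let $r<1$ and let $\epsilon>0$. There exists $\tilde\Sigma\in\mathcal S$ without branch points such that*

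$$\mathrm{Area}(\tilde\Sigma)\leq2\,\mathrm{Area}(\Sigma)+\epsilon,\qquad\mathrm{Area}(\tilde\Sigma\cap B_r)\geq\mathrm{Area}(\Sigma\cap B_r)-\epsilon.$$

**Proof:** Upon shrinking $M$ slightly, there are finitely many branch points, all interior. Since $F$ is even, the antipodal map of $S$ is antiholomorphic and preserves (2.1). Thus $(\overline M,-g,-h)$ is a bordered surface with the same map $X$. In the disjoint union of the two, branch points occur in pairs with equal positions, equal orders and opposite normals. We will remove one pair whilst preserving the jets at the set $P$ of the others. By Lemma 4.2.2, the result will then follow by induction.

After a translation, which we undo at the end, the pair consists of two zeroes of multiplicity $n\geq2$ with normals $\pm\nu$. Since $\ell$ is odd, $\delta_\nu+\delta_{-\nu}$ annihilates the kernel of $L$ over $S$. There is therefore a solution with logarithmic poles at $\pm\nu$, which is the anisotropic catenoid. Let $\Sigma'$ be its pull-back to the $n$-sheeted cyclic cover ramified at $\pm\nu$, with the empty marking. Its ends match the pair and, by (2.5), it has no branch points.

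If $v$ is a smooth solution over this cover, then $X_v$ has at most two ends, each of multiplicity less than $n$, and so is constant by (2.5). The cokernel of the problem defining $E(\Sigma')$ thus consists of the functions $\langle\xi,\ell(g')\rangle$ with $\xi\perp\nu$. Choosing $\Psi$ to be two-dimensional and dual to this space, we obtain (4.1).

We tilt by $\tau\in\mathbb C$ at the second end only, so that its normal becomes $\nu_\tau$, where $\nu_0=-\nu$. By Lemma 4.2.1, there is a continuous family $u_{\rho,\tau}\in E_{\rho,\tau}$, with $u_{0,0}=(h,h')$, having the prescribed jets at $P$. Let $\psi(\rho,\tau)\in\Psi$ be the source of its rescaled restriction to $K'$. For $\rho=0$, pairing the equation with $\langle\xi,\ell(g_\tau')\rangle$ gives

$$\int\psi(0,\tau)\langle\xi,\ell(g')\rangle=-c(\tau)\langle\xi,\ell(\nu_\tau)\rangle\quad\text{for all }\xi\perp\nu,$$

where $c(\tau)\neq0$ is the mass of the second pole. The component of $\ell(\nu_\tau)$ in $\nu^\perp$ is a local diffeomorphism in $\tau$ which vanishes at $0$. Hence $\psi(0,\cdot)$ has non-zero degree over every small circle about $0$.

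It follows that there are arbitrarily small $\rho>0$ and $\tau$ such that $\psi(\rho,\tau)=0$, and $u_{\rho,\tau}$ is then a solution. By Lemma 4.2.2, it has no branch points outside small discs about $P$. Over each such disc, the winding number of $q$ is unchanged and is accounted for by the centre. Its branch points are therefore exactly the points of $P$. $\square$

# 5 - Iteration and conclusion.

**5.1 - The iteration.** Let $\Sigma_*$ be as in Theorem 3.3.1, with ends of multiplicities $n_1,\dots,n_J$, and set $N_*:=\sum n_j<Z_*$. By Lemma 2.4.1, the normals of these ends may be prescribed independently in non-empty open sets $U_1,\dots,U_J$. Fix an integer $k\geq3$ and a number $\Lambda$ such that

$$kN_*<\Lambda<(k-2)Z_*.$$

**Lemma 5.1.1**

*For every $\Sigma\in\mathcal S$, there exists $\Sigma^+\in\mathcal S$ such that*

$$Z(\Sigma^+)\geq(k-2)Z_*Z(\Sigma),\qquad\mathrm{Area}(\Sigma^+)\leq\Lambda\,\mathrm{Area}(\Sigma).$$

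**Proof:** Since every component has a boundary, a bordered surface has cyclic covers of any degree which are totally ramified over any given finite set. The pull-back of an element of $\mathcal S$ to such a cover lies in $\mathcal S$. Its area, and the multiplicities of the zeroes in this set, are multiplied by the degree.

Fix $j$, and take a $k$-sheeted cover of $\Sigma$ totally ramified over all its zeroes. Using Theorem 4.3.1, insert at each zero in turn a surface given by Lemma 2.4.2 with $U=U_j$. A zero of multiplicity $km$ yields $km-2\geq(k-2)m$ simple zeroes. We thus obtain at least $Z':=(k-2)Z(\Sigma)$ simple zeroes with normals in $U_j$. Let $\Sigma_j$ be an $n_j$-sheeted cover totally ramified over $Z'$ of them.

The area of the disjoint union of the $\Sigma_j$ is as close as we wish to $kN_*\mathrm{Area}(\Sigma)$. This union contains $Z'$ disjoint $J$-tuples of zeroes, each of which matches the ends of a regular perturbation of $\Sigma_*$. Inserting these one at a time yields zeroes of total multiplicity $Z'Z_*$, with arbitrarily small change of area. $\square$

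**Theorem 5.1.2**

*There exists $\delta>0$ such that, for all $C>0$, there are $r\in]0,1/2[$ and a surface $\Sigma\in\mathcal S$ without branch points satisfying*

$$\mathrm{Area}(\Sigma\cap B_r)>Cr^2\big(\mathrm{Area}(\Sigma)+\mathrm{Area}(\Sigma)^{1+\delta}\big).$$

**Proof:** Choose $\delta>0$ such that $\Lambda^{1+\delta}<(k-2)Z_*$. Removing a small disc about the end of a surface given by Lemma 2.4.2 yields an element of $\mathcal S$ with at least one zero. After $i$ applications of Lemma 5.1.1, its area is $O(\Lambda^i)$ and its zeroes have total multiplicity $Z_i\geq((k-2)Z_*)^i$. Its area in $B_r$ is asymptotic to $\pi Z_ir^2$ as $r\to0$. The result follows by Theorem 4.4.1, upon choosing first $i$ large and then $r$ small. $\square$

**5.2 - Proof of Theorem A.** Let $F$ be a non-ellipsoidal elliptic integrand on $\mathbb R^{n+1}$. The parallelogram law fails for some pair of vectors. Let $\Pi$ be a three-dimensional subspace containing them. Then $F|_\Pi$ is a non-ellipsoidal elliptic integrand, and we let $\Sigma$ and $r$ be given by Theorem 5.1.2 in $\Pi$.

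The normal of $\Sigma\times\Pi^\perp$ lies in $\Pi$ and its shape operator vanishes over $\Pi^\perp$, so that this product is $F$-minimal. The part lying in $B_1$ is properly immersed, and its volume is at most a dimensional constant times $\mathrm{Area}(\Sigma)$. Its volume in $B_{2r}$ is at least a dimensional constant times $r^{n-2}\mathrm{Area}(\Sigma\cap B_r)$. Since $C$ is arbitrary, the required inequality holds. Finally, $v\mapsto v+v^{1+\delta}$ is superadditive, so that it also holds for one of the connected components. $\square$

# A - Terminology, conventions and standard results.

## A.1 - General definitions.

(1) $B_r$ is the open ball of radius $r$ about the origin. Areas and volumes are those of the parametrisation, so that multiplicities are counted.

(2) $\langle\cdot,\cdot\rangle$ is extended complex bilinearly.

(3) A *disc* in a closed surface is an open subset homeomorphic to the plane. Its complement is connected. Functions in $H_0^1$ are extended by zero.

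(4) $\lambda_i(\Omega)$ is the $i$-th Dirichlet eigenvalue of $Q$ over $\Omega$. Its sign does not depend on the area form used.

## A.2 - Elliptic equations over surfaces.

(1) *The similarity principle* (c.f. [21]). If $f\in L^1_{\rm loc}$ satisfies $f_{\bar z}=cf$ weakly with $c$ bounded, then locally $f$ is the product of a holomorphic function and $e^s$, where $s\in W^{1,p}$ for all finite $p$.

(2) *Zeroes* (c.f. [10]). A non-trivial solution vanishes to finite order $s$ at each point, and its lowest Taylor term is harmonic. Near a zero, its nodal set consists of $2s$ arcs meeting at equal angles.

(3) *Poles.* Hadamard's construction gives a local fundamental solution $\Gamma(z,z')=\Gamma_1\log|z-z'|+\Gamma_2$, with $L\Gamma(\cdot,z')=2\pi\delta_{z'}$, where $\Gamma_1$ and $\Gamma_2$ are smooth and $\Gamma_1(z,z)=1$. A solution has a *pole of order at most $m$* at $0$ when it differs from a smooth solution by
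$$\sum_{j=0}^m\mathrm{Re}\big(c_j\partial_{z'}^j\Gamma(z,0)\big),\qquad c_0\in\mathbb R.$$
This principal part depends on $2m+1$ real parameters. Its leading term is a multiple of $\mathrm{Re}(c_mz^{-m})$, or $c_0\log|z|$ when $m=0$. By Green's formula, it is controlled by the values of the solution over a surrounding annulus. Every solution of polynomial growth at a puncture is of this form. Indeed, it extends as a distribution, and the mixed derivatives of $\delta$ in $Lu$ are removed by adding to $u$ a distribution supported at the puncture.

(4) *The resolvent.* If the first Dirichlet eigenvalue of $-L$, or of $-\Delta$, over an open subset of a closed surface is at least $c>0$, then its inverse is bounded from $L^2$ into $L^\infty$, with a bound independent of the subset.

(5) *Šverák's theorem* [18]. Let $\Omega_i$ be discs in a closed surface $M$ whose complements converge in the Hausdorff sense to a non-trivial continuum $M\setminus\Omega$. Every weak $H^1$ limit of functions in $H_0^1(\Omega_i)$ lies in $H_0^1(\Omega)$. This is proved in [18] for uniformly bounded planar open sets whose complements have boundedly many components. The present case follows by a partition of unity subordinate to small coordinate discs.

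## A.3 - Families of subspaces.

**Lemma A.3.1**

*Let $(E_\lambda)$ be finite-dimensional subspaces of a Banach space, indexed by a metric space with base point $0$. Suppose that $\dim E_\lambda\geq\dim E_0$ for all $\lambda$. Suppose also that, whenever $\lambda_i\to\lambda$, every bounded sequence $u_i\in E_{\lambda_i}$ has a subsequence converging to an element of $E_\lambda$. Then, for $\lambda$ near $0$, there are isomorphisms $\mathcal T_\lambda:E_0\to E_\lambda$, depending continuously on $\lambda$, with $\mathcal T_0=\mathrm{Id}$.*

**Proof:** Let $\pi$ be a bounded projection onto $E_0$. By compactness, for $\lambda$ near $0$, $\|\pi u-u\|\leq\|u\|/2$ over $E_\lambda$. Thus $\pi|_{E_\lambda}$ is injective, and so bijective. Its inverse $\mathcal T_\lambda$ has norm at most $2$. If $\lambda_i\to\lambda$, every limit point of $\mathcal T_{\lambda_i}u$ lies in $E_\lambda$ and projects to $u$, and so equals $\mathcal T_\lambda u$. $\square$

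# B - Bibliography.

[1] Allard W. K., A characterization of the area integrand, *Symposia Mathematica* **XIV**, Academic Press, (1974), 429–444

[2] Almgren F. J., Schoen R., Simon L., Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals, *Acta Math.* **139**, (1977), 217–265

[3] Barbosa J. L., do Carmo M., On the size of a stable minimal surface in $\mathbb R^3$, *Amer. J. Math.* **98**, (1976), 515–528

[4] De Philippis G., Gennaioli L., Pigati A., Rindler F., Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael-Simon inequality, arXiv:2609.34573

[5] De Philippis G., Pigati A., Michael-Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, *Ars Inveniendi Analytica*, (2026), Paper No. 3

[6] De Rosa A., Lectures on existence and regularity of anisotropic minimal surfaces, arXiv:2608.10275

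[7] De Rosa A., Resende R., Boundary regularity for anisotropic minimal Lipschitz graphs, arXiv:2305.11258

[8] Eisenbud D., Harris J., Limit linear series: basic theory, *Invent. Math.* **85**, (1986), 337–371

[9] Firester B., Tsiamis R., The anisotropic Michael-Simon inequality, arXiv:2608.31164

[10] Hartman P., Wintner A., On the local behavior of solutions of non-parabolic partial differential equations, *Amer. J. Math.* **75**, (1953), 449–476

[11] Helffer B., Hoffmann-Ostenhof T., Terracini S., On spectral minimal partitions: the case of the sphere, arXiv:0903.3326

[12] Inoue T., On the Gauss map of anisotropic minimal surfaces and applications to the Morse index estimates, arXiv:2412.20502

[13] Mazzeo R., Pacard F., Constant mean curvature surfaces with Delaunay ends, *Comm. Anal. Geom.* **9**, (2001), 169–237

[14] Montiel S., Ros A., Schrödinger operators associated to a holomorphic map, *Lecture Notes in Math.* **1481**, Springer, (1991), 147–174

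[15] Pham D., A monotonicity formula for anisotropic minimal hypersurfaces, arXiv:2601.08942

[16] Rosenberg H., Toubiana E., Complete minimal surfaces and minimal herissons, *J. Differential Geom.* **28**, (1988), 115–132

[17] Strebel K., *Quadratic differentials*, Springer, (1984)

[18] Šverák V., On optimal shape design, *J. Math. Pures Appl.* **72**, (1993), 537–551

[19] Tavares H., Terracini S., Regularity of the nodal set of segregated critical configurations under a weak reflection law, *Calc. Var.* **45**, (2012), 273–317

[20] Traizet M., An embedded minimal surface with no symmetries, *J. Differential Geom.* **60**, (2002), 103–153

[21] Vekua I. N., *Generalized analytic functions*, Pergamon Press, (1962)
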